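\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\sect}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\medskip\noindent\ignorespaces}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\sa}{\mathsf a}
\newcommand{\sn}{\mathsf n}
\newcommand{\opl}{\mathsf l}
\newcommand{\opr}{\mathsf r}
\newcommand{\unu}{{\underline\nu}}
\newcommand{\umu}{{\underline\mu}}
\newcommand{\ii}{{\bf i}}
\newcommand{\jj}{{\bf j}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ind}{ind}
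\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\END}{END}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}

\title{Matrix factorizations and the positive half of quantum $\gl(m|n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $m$ and $n$, and for every choice of simple roots, we categorify an integral form of the positive half of quantum $\gl(m|n)$, with its multiplication and comultiplication. The categories consist of matrix factorizations on spaces of quiver representations. For $\gl(1|2)$ they recover Khovanov's dg rings over $\C$.
\end{abstract}

\sect{Lie superalgebra $\gl(m|n)$, its positive halves and their integral forms}
A system of simple roots for $\gl(m|n)$ is recorded by a sequence $s=(s_1,\dots,s_N)$ of $m$ signs $+1$ and $n$ signs $-1$. We call $s$ \emph{standard} if it changes sign at most once. Put $I=\{1,\dots,N-1\}$, $\epsilon_c\cdot\epsilon_d=s_c\delta_{cd}$ and $\alpha_i=\epsilon_i-\epsilon_{i+1}$. By a \emph{root} we mean a positive root
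$$\epsilon_c-\epsilon_d=\alpha_c+\dots+\alpha_{d-1},\qquad c<d.$$
It is odd if $s_c\ne s_d$ and even otherwise. The parity $p$ extends additively to \emph{dimension vectors} $\nu=\sum\nu_i\alpha_i$, $\nu_i\ge0$. Set
$$t(\mu,\nu)=(-1)^{p(\mu)p(\nu)}q^{-\mu\cdot\nu}.$$

The quantum shuffle algebra $\mathrm{Sh}$ is the $\Q(q)$-vector space with basis the words in the alphabet $I$. The product of two words is the sum of their shuffles, with a factor $t(\alpha_i,\alpha_j)$ whenever a letter $i$ of the first word lands to the right of a letter $j$ of the second. Deconcatenation makes $\mathrm{Sh}$ a twisted bialgebra, for the product $(x\otimes y)(x'\otimes y')=t(|y|,|x'|)\,xx'\otimes yy'$. The positive half $U_q^+$ is the subalgebra generated by the one-letter words $E_i$. Equivalently, it is the quotient of the free algebra by the radical of Lusztig's bilinear form. We need one fact about it, the PBW theorem \cite{Yam}, see also \cite{CHW}: the dimension of $U^+_q(\nu)$ is the number of decompositions
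\begin{equation}\label{kostant}
\nu=\sum_\beta r_\beta\beta,\qquad r_\beta\in\Z_{\ge0},\quad r_\beta\le1\text{ for odd roots }\beta.
\end{equation}

Define root vectors by $\theta_{\alpha_c}=E_c$ and
$$\theta_{\gamma+\alpha_j}=E_j\theta_\gamma-t(\alpha_j,\gamma)\,\theta_\gamma E_j,\qquad \gamma=\epsilon_c-\epsilon_j.$$
In this commutator every shuffle cancels except the one that puts $j$ first. So for $\beta=\epsilon_c-\epsilon_d$,
\begin{equation}\label{rootword}
\theta_\beta=\prod_{c<j<d}(1-q^{2s_j})\cdot w_\beta,\qquad w_\beta=(d-1,\dots,c+1,c).
\end{equation}
Let $o(\beta)$ be the number of odd simple roots in $\beta$, and put
$$E_\beta=(q-q^{-1})^{-\lfloor o(\beta)/2\rfloor}\,\theta_\beta,\qquad E_\beta^{(r)}=E_\beta^r/[r]!.$$
The integral form $U^+_\Z$ is the $\Z[q,q^{-1}]$-subalgebra generated by the $E_\beta$ with $\beta$ odd and the $E_\beta^{(r)}$ with $\beta$ even.

For standard $s$ this is the usual integral form, generated by the odd $E_i$ and the divided powers of the even $E_i$. Indeed, $E_\beta=\theta_\beta$ in this case. For even $\beta$ it is, up to a unit, one of Lusztig's root vectors for $\mathfrak{sl}(m)$ or $\mathfrak{sl}(n)$, and the divided powers of these lie in the usual form \cite[Chapter 41]{Lus}.

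\sect{Earlier categorifications}
When $n=0$, the algebra $U^+_\Z$ is categorified by KLR algebras \cite{KL,Rou}. Khovanov \cite{Kh} categorified it for $\gl(1|2)$ by dg rings. He left open the case $m,n\ge2$, and asked for a geometric interpretation of his rings. Khovanov and Sussan \cite{KS} treated $\gl(m|1)$, with an isomorphism stated over $\Q(q)$, and Hill and Wang \cite{HW} treated superalgebras without isotropic odd simple roots. Yang \cite{Yang} announces joint work with L.~Luo and R.~Yang that categorifies $U_q(\gl_{m|n})$ by spherical--Whittaker sheaves. We have not seen that work.

Two things change when $m,n\ge2$. Dots of $q$-degrees $2$ and $-2$ occur in the same diagram, and the odd generator satisfies an extra, quartic, Serre relation. We give the dots of negative $q$-degree cohomological degree $2$, and we account for the quartic relation by a quartic term in a potential.

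The tools come from categorical Donaldson--Thomas theory. Quivers with potential of the kind used here have been related to quantum loop and toroidal superalgebras in \cite{VV,Neg}, and coherent Hall categories to KLR algebras in \cite{SVV}. The Hall product of matrix factorizations is due to P\u adurariu \cite{Pad}. Our categories are graded versions of the windows of \cite{SvB,HLS}, called quasi-BPS categories in \cite{PT2}, and a coproduct on such categories appears in \cite{PT1}. Wall-crossing for windows by means of Kn\"orrer periodicity is used in \cite{Toda}, and the pattern of our decomposition follows PBW theory for KLR algebras \cite{McN}. Our contribution is to compute these categories for $\gl(m|n)$ and to identify their Grothendieck groups.

\sect{Matrix factorizations on quiver spaces}
We work over $\C$. Take the quiver with vertex set $I$, arrows $a_j\colon j-1\to j$ and $b_j\colon j\to j-1$ for $2\le j\le N-1$, and a loop $x_i$ at each vertex $i$ with $\alpha_i$ even. Let $X_\nu$ be its space of representations on $V=\bigoplus V_i$, $V_i=\C^{\nu_i}$, and let $G_\nu=\prod GL(V_i)$. Put $\opl_i=a_ib_i$ and $\opr_i=b_{i+1}a_{i+1}$, with $\opl_1=0$ and $\opr_{N-1}=0$. The potential is
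$$W=\sum_{i\text{ even}}s_i\tr\big(x_i(\opl_i-\opr_i)\big)+\sum_{i\text{ odd}}s_i\tr(\opl_i\opr_i),$$
where the parity of a vertex $i$ means that of $\alpha_i$. A bidegree lists the cohomological degree first and the $q$-degree second. Give the matrix entries the bidegrees
$$\deg a_j=0,\quad \deg b_j=\omega_{-s_j},\quad \deg x_i=\omega_{s_i},\qquad\text{where }\omega_+=(0,2),\ \omega_-=(2,-2).$$
Then $W$ has bidegree $(2,0)$.

Let $\sa_{ij}\in\{0,1\}$ be the number of arrows $i\to j$, and $\sn_{ij}=\sa_{ij}-\delta_{ij}$. Both are symmetric in $i,j$. Let $\Pi$ index the standard basis of $V$. We call its elements \emph{slots}. Each slot $k$ has a colour $\bar k\in I$ and gives a weight $e_k$ of the diagonal torus. We abbreviate $\sa_{\bar k\bar l}$ to $\sa_{kl}$, and likewise for $\sn$. For $J\subset\Pi$ and a weight $\xi=\sum\xi_ke_k$, put
$$\xi(J)=\sum_{k\in J}\xi_k,\qquad \sa(J)=\sum_{k\in J,\,l\notin J}\sa_{kl},\qquad \sn(J)=\sum_{k\in J,\,l\notin J}\sn_{kl}.$$
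Counting the slots of $J$ by colour gives its dimension vector.

A \emph{factorization} is a module $M=\C[X_\nu]\otimes U$ with an equivariant $\C[X_\nu]$-linear endomorphism $d$ of bidegree $(1,0)$ such that $d^2=W$. Here $U$ is a finite-dimensional bigraded representation of $G_\nu$, twisted formally by half-integral powers of determinants so that its weights satisfy $\xi_k\in\frac12\sum_{l\ne k}\sn_{kl}+\Z$. Equivariant maps of all bidegrees form a complex $\HOM(M,M')$, and we pass to the homotopy category. It is triangulated, and the shift raising the $q$-degree acts by $q$ on Grothendieck groups.

Since $X_\nu$ is smooth and affine and $G_\nu$ is reductive, this is also the derived category of equivariant coherent factorizations. We use the standard formalism for these: pullback, proper pushforward, base change, the projection formula and Grothendieck duality \cite{BFK,EP,Hir}.

The \emph{fibre} $\overline M$ is the cohomology of the restriction of $M$ to the origin. We call $M$ \emph{minimal} if $d$ vanishes at the origin, so that $U=\overline M$.

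\begin{lemma}\label{minimal}
Every factorization is homotopy equivalent to a minimal one. A morphism that is bijective on fibres is invertible, and idempotents split.
\end{lemma}
\pf Put $\ell(a,b)=2a+b$, so that $\ell(\omega_\pm)=2$. After correcting $\ell$ by a central cocharacter of $G_\nu$, the entries of $a_j$ and $b_j$ have degree $1$, and the graded Nakayama lemma applies. Choose an invariant bigraded complement $U'\subset U$ to the kernel of $d$ at the origin. Then $U'$ and $dU'$ freely generate a contractible subfactorization with minimal quotient. This proves the first claim, and the second follows by taking cones. The closed endomorphisms of bidegree $0$ form a finite-dimensional algebra. So idempotents lift to it, and their images are again free. \qed

Define the \emph{window} $\cM(\nu)$ to be the full subcategory of those $M$ for which every weight $\xi$ of $\overline M$ satisfies
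\begin{equation}\label{window}
|\xi(J)|\le\tfrac12\sn(J)\qquad\text{for all }J\subset\Pi.
\end{equation}
It is closed under shifts, cones and summands. Note that $\xi(\Pi)=0$. For odd $i$ we have $\sn_{ii}=-1$, so $\cM(2\alpha_i)=0$. Let $\cE_i\in\cM(\alpha_i)$ be the structure sheaf, with $d=0$.

For a list $\unu=(\nu^1,\nu^2,\dots)$, let $X_\unu$ and $G_\unu$ be the products of the spaces and groups of its members, and add the potentials. Imposing (\ref{window}) for each member defines $\cM(\unu)$.

\sect{Induction and restriction}
Let $\unu$ be a list with sum $\nu$. Split $V=V^1\oplus V^2\oplus\cdots$ and $\Pi=\Pi^1\sqcup\Pi^2\sqcup\cdots$ accordingly. Put $J_u=\Pi^1\cup\dots\cup\Pi^u$, and write $k\prec l$ if $k$ lies in an earlier block than $l$. Let $P\subset G=G_\nu$ and $Y\subset X=X_\nu$ consist of the elements that preserve the flag $V^1\subset V^1\oplus V^2\subset\cdots$. We have maps of quotient stacks
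$$[X_\unu/G_\unu]\xleftarrow{\ \varpi\ }[Y/P]\xrightarrow{\ \pi\ }[X/G]$$
compatible with the potentials. The map $\pi$ is proper, and $\pi^*$ has the left adjoint $\pi_!=\pi_*(-\otimes\omega_\pi[\dim\pi])$.

Define bidegrees
$$\kappa_{ij}=\big(p(\alpha_i)p(\alpha_j)-\sa_{ij},\ -\alpha_i\cdot\alpha_j\big)\quad(i<j),\qquad \kappa_{ij}=0\quad(i\ge j).$$
Let $\cL$ be the tensor product, over all pairs $k\prec l$, of a line of weight $\frac12\sn_{kl}(e_k-e_l)$ and bidegree $\kappa_{\bar k\bar l}$. It is a twisted character of $G_\unu$, whose weight we call $\tau$. Set
$$\Ind_\unu M=\pi_!(\varpi^*M\otimes\cL),\qquad M*M'=\Ind(M\boxtimes M').$$
Base change shows that induction is transitive, so $*$ is associative \cite{Pad}. For a word $\ii=(i_1,i_2,\dots)$ put $\cE_\ii=\cE_{i_1}*\cE_{i_2}*\cdots$.

Let $\lambda$ be a cocharacter that acts on the $V^u$ by scalars, with strictly decreasing weights $\lambda_u$. We have $\tau(J_u)=\frac12\sn(J_u)$, so a weight $\xi$ satisfying (\ref{window}) has
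\begin{equation}\label{top}
\langle\lambda,\xi-\tau\rangle=\sum_u(\lambda_u-\lambda_{u+1})\big(\xi(J_u)-\tfrac12\sn(J_u)\big)\le0.
\end{equation}
We call $\xi$ a \emph{top} weight if equality holds. For $F\in\cM(\nu)$, let $\Res_\unu F$ be the $\lambda$-invariant part of $F|_{X_\unu}\otimes\cL^{-1}$. Its fibre is the top part of $\overline F$, tensored with $\cL^{-1}$. Both functors are defined in the same way for a refinement of any list.

\begin{theorem}\label{main}
Let $m,n$ and the sequence $s$ be arbitrary.
\begin{enumerate}
\item[(a)] Induction and restriction make $K_0(\cM)=\bigoplus_\nu K_0(\cM(\nu))$ a twisted bialgebra over $\Z[q,q^{-1}]$. There is an isomorphism of twisted bialgebras
$$K_0(\cM)\cong U^+_\Z,\qquad[\cE_i]\mapsto E_i.$$
\item[(b)] The category $\cM(\nu)$ has a semiorthogonal decomposition indexed by the decompositions (\ref{kostant}). Each piece is generated by one object, whose class is an ordered product of the $E_\beta^{(r_\beta)}$ and whose endomorphisms form a polynomial ring.
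\item[(c)] If $s$ is standard, then $\cM(\nu)$ is equivalent to the compact derived category of the graded dg ring
$$R(\nu)=\END\Big(\bigoplus_\ii\cE_\ii\Big),$$
where $\ii$ runs over the words of dimension $\nu$. Hence $\bigoplus_\nu K_0(R(\nu))\cong U^+_\Z$.
\end{enumerate}
\end{theorem}

The proof occupies the next five sections. We then compare $R(\nu)$ with the diagrammatic rings.

\sect{Fibres of induced objects}
Order the slots of each colour compatibly with $\prec$. An irreducible representation of $G$ has an infinitesimal character $\zeta$, which is its highest weight plus $\rho$, taken up to permutations of slots of equal colour. Among sets $J$ of a given dimension vector, the maxima of $\xi(J)$ over all weights $\xi$, and of $\zeta(J)$ for dominant $\zeta$, are attained on the initial segment. For that segment $\rho(J)=\frac12(\sa(J)-\sn(J))$. So (\ref{window}) is equivalent to
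\begin{equation}\label{zonotope}
|\zeta(J)|\le\tfrac12\sa(J)\qquad\text{for all }J.
\end{equation}
Call $J$ \emph{tight} if $\zeta(J)=\frac12\sa(J)$. The same argument shows that the representation has a top weight for $\unu$ exactly when $\zeta$ has tight sets of dimensions $\nu^1,\ \nu^1+\nu^2,\dots$. These sets form a chain, since they are initial segments.

Factor $\pi$ as the closed embedding $\iota\colon[Y/P]\to[X/P]$ followed by a flag bundle. By the Koszul resolution, $\iota^*\iota_!M'$ has a finite filtration with quotients $M'\otimes\Lambda^e(X/Y)$, and the unit of adjunction is the inclusion of the step $e=0$. Here the vector dual to a coordinate of bidegree $\delta$ has bidegree $(1,0)-\delta$. By base change, the restriction of $\Ind M$ to the origin has a finite filtration with quotients
\begin{equation}\label{fibre}
\ind\big(\overline M\otimes\cL\otimes\Lambda^e(X/Y)\big),\qquad e\ge0,
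\end{equation}
where $\ind$ is left adjoint to restriction from $G$ to $P$ on derived categories of representations.

Bott's theorem computes $\ind$ of an irreducible $G_\unu$-module of highest weight $\xi$. It vanishes if $\xi+\rho$ is singular. Otherwise it is the irreducible $G$-module with infinitesimal character $\xi+\rho$, in cohomological degree minus the number of inversions of $\xi+\rho$. The weights of $X/Y$ are the $e_l-e_k$ with $k\prec l$ and $\sa_{kl}=1$. So every irreducible that contributes to (\ref{fibre}) has infinitesimal character
\begin{equation}\label{zeta}
\zeta=\zeta^1+\zeta^2+\dots+\tfrac12\sum_{k\prec l}\varepsilon_{kl}(e_k-e_l),\qquad\varepsilon_{kl}=\pm\sa_{kl}.
\end{equation}
Here $(\zeta^1,\zeta^2,\dots)$ is an infinitesimal character of $\overline M$, and $\varepsilon_{kl}=\sa_{kl}$ for all pairs exactly when $e=0$.

\begin{lemma}\label{tight}
If $M\in\cM(\unu)$, then every $\zeta$ in (\ref{zeta}) satisfies (\ref{zonotope}). A set $J$ is tight for $\zeta$ if and only if each $J\cap\Pi^u$ is tight for $\zeta^u$ and, for all pairs $k\prec l$ separated by $J$,
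$$\varepsilon_{kl}=\sa_{kl}\ \text{ if }k\in J,\qquad\varepsilon_{kl}=-\sa_{kl}\ \text{ if }l\in J.$$
\end{lemma}
\pf Evaluate (\ref{zeta}) on $J$ and bound each term. The bounds add up to $\frac12\sa(J)$. \qed

\begin{lemma}\label{adjoint}
Induction and restriction preserve windows. Restriction is transitive and is right adjoint to induction.
\end{lemma}
\pf Induction preserves windows by Lemma~\ref{tight}. If $\xi$ is a top weight and $J\subset\Pi^u$, then (\ref{window}) for $J_{u-1}\cup J$ gives
$$(\xi-\tau)(J)\le\tfrac12\sum_{k\in J,\ l\in\Pi^u\setminus J}\sn_{kl},$$
with equality for $J=\Pi^u$. So restriction preserves windows. It is transitive by (\ref{top}).

Take $F$ minimal. The complex $\HOM(\Ind M,F)$ computes the $G_\unu$-invariant cohomology of the nilradical $\mathfrak u$ of $\operatorname{Lie}P$ with coefficients in $\Hom_{\C[Y]}(\varpi^*M\otimes\cL,F|_Y)$. The cocharacter $\lambda$ acts trivially on $M$ and with nonpositive weights on $\overline F\otimes\cL^{-1}$. It acts with negative weights on $\mathfrak u^*$ and on the coordinates of $Y$ that vanish on $X_\unu$. The invariants are therefore $\HOM(M,\Res F)$. \qed

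\sect{The character map}
Write $q^{(a,b)}=(-1)^aq^b$, and let $\chi(U)=\sum_\delta q^\delta\dim U_\delta$ for a bigraded space $U$. Regarding a word as a list of simple roots, define
$$\ch\colon K_0(\cM)\to\mathrm{Sh},\qquad\ch F=\sum_\jj\chi\big(\overline{\Res_\jj F}\big)\,\jj.$$
Define $\ch\colon K_0(\cM(\mu,\mu'))\to\mathrm{Sh}\otimes\mathrm{Sh}$ in the same way.

\begin{lemma}\label{character}
The map $\ch$ takes $\cE_i$ to $E_i$, induction to the shuffle product, and restriction to deconcatenation.
\end{lemma}
\pf The first claim is clear, and the last is transitivity of restriction.

Let $f_M(z)$ be the Euler characteristic of $\overline M$ as a character of the diagonal torus, with coordinates $z_k$. Formula (\ref{fibre}) and Weyl's character formula give
$$f_{M*M'}=\sum_Jf_M(z_J)\,f_{M'}(z_{\Pi\setminus J})\prod_{k\in J,\ l\notin J}\Xi_{\bar k\bar l}(z_l/z_k),$$
where $J$ runs over the sets with the dimension vector of $M$, and
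$$\Xi_{ij}(z)=q^{\kappa_{ij}}\,z^{-\sn_{ij}/2}\,(1-z)^{-\delta_{ij}}\prod_{h\colon i\to j}(1-q^{-\deg h}z).$$
To extract the coefficient of a word $\jj$, order all slots so that their colours spell $\jj$, divide by the character of the line $\cL$ for $\jj$, and let $z_l/z_k\to0$ for all $k<l$.

Consider a pair $k\in J$, $l\notin J$, of colours $i,j$. If $k<l$, it contributes $1$. If $l<k$, it contributes
$$(-1)^{\sn_{ij}}\,q^{\kappa_{ij}-\kappa_{ji}}\prod_{h\colon i\to j}q^{-\deg h}.$$
For $i=j$ this is $q^{-2s_i}$ if $i$ is even and $-1$ if $i$ is odd. For $i<j$ it is $t(\alpha_i,\alpha_j)$, by the choice of $\kappa_{ij}$. For $i>j$ it is $t(\alpha_i,\alpha_j)^{-1}q^{-2\alpha_i\cdot\alpha_j}$. In all cases it equals $t(\alpha_i,\alpha_j)$, as the shuffle product requires. \qed

\sect{Decomposition by slopes}
Fix integers $\vartheta_1>\dots>\vartheta_{N-1}$, and define the slope
$$\sigma(\nu)=\frac{\vartheta(\nu)}{|\nu|},\qquad\vartheta(\nu)=\sum\vartheta_i\nu_i,\quad|\nu|=\sum\nu_i.$$
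Choose them so that distinct roots have distinct slopes. The \emph{polygon} of a list joins the points $(|\mu|,\vartheta(\mu))$, where $\mu$ runs over its partial sums. A Harder--Narasimhan (HN) list has nonzero members of strictly decreasing slopes. Totally order the HN lists with sum $\nu$ by the area under their polygons, breaking ties arbitrarily.

Let $\cS(\unu)\subset\cM(\unu)$ consist of the objects killed by restriction along every splitting $\nu^u=\mu+\mu'$ with $\sigma(\mu)>\sigma(\nu^u)$. Equivalently, for every infinitesimal character of the fibre, all nonempty tight subsets of $\Pi^u$ have slope at most $\sigma(\nu^u)$.

\begin{lemma}\label{HN}
For each HN list $\unu$, the functor $\Ind_\unu$ is fully faithful on $\cS(\unu)$. The images, over all HN lists with sum $\nu$, form a semiorthogonal decomposition of $\cM(\nu)$.
\end{lemma}
\pf Let $M\in\cS(\unu)$, let $\zeta$ be as in (\ref{zeta}), and let $J$ be tight for $\zeta$. Lemma~\ref{tight} gives
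$$\vartheta(J)\le\sum_u|J\cap\Pi^u|\,\sigma(\nu^u).$$
So the point $(|J|,\vartheta(J))$ lies on or below the polygon of $\unu$, and it is the $u$-th vertex only if $J=J_u$. It follows that $\Res_\umu\Ind_\unu M=0$ for every HN list $\umu>\unu$. By adjunction, this is semiorthogonality.

It also follows that a term of (\ref{fibre}) contributes to $\Res_\unu\Ind_\unu M$ only if all the $J_u$ are tight, which forces $e=0$. For $e=0$, each $J_u$ is tight, and is the only tight set of its dimension vector. Exchanging two slots then shows that $\zeta_k>\zeta_l$ whenever $k\prec l$ have the same colour. Thus $\ind$ takes each irreducible summand of $\overline M\otimes\cL$ to an irreducible $G$-module in the same degree, whose top part is that summand. The unit $M\to\Res\Ind M$ is therefore bijective on fibres, hence invertible. This is full faithfulness.

Finally, let $0\ne F\in\cM(\nu)$, and let $\unu$ be the largest HN list with $\Res_\unu F\ne0$. Then $\Res_\unu F\in\cS(\unu)$. For otherwise, restriction would be nonzero for a refinement of $\unu$ with a vertex above the polygon of $\unu$. By transitivity it would be nonzero for the concave envelope of that refinement, which is a larger HN list. The cone of $\Ind_\unu\Res_\unu F\to F$ is killed by $\Res_\umu$ for all $\umu\ge\unu$. Repeating the construction, we reach zero. \qed

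\sect{Semistable categories}
We now compute $\cS(\unu)$. A quiver representation is semistable if no nonzero subrepresentation has larger slope, and stable if all nonzero proper ones have smaller slope. For a root $\beta=\epsilon_c-\epsilon_d$, let $X^\circ\subset X_{r\beta}$ be the affine open set on which $a_{c+1},\dots,a_{d-1}$ are invertible. The next lemma is where the quartic terms of $W$ are essential.

\begin{lemma}\label{critical}
Every nonzero semistable critical point of $W$ has dimension $r\beta$ for a root $\beta$, and lies in $X^\circ$. Every point of $X^\circ$ is semistable.
\end{lemma}
\pf Put $(u_i,v_i)=(x_i,x_i)$ for even $i$ and $(u_i,v_i)=(\opr_i,\opl_i)$ for odd $i$. The critical equations are
$$u_ja_j=a_jv_{j-1},\qquad b_ju_j=v_{j-1}b_j,\qquad\opl_i=\opr_i\ \ (i\text{ even}).$$
Define operators $z^\pm$ on $V$ by letting $z^{s_i}=u_i$ and $z^{-s_i}=\opl_i$ on $V_i$. Then also $z^{s_{i+1}}=v_i$ and $z^{-s_{i+1}}=\opr_i$ on $V_i$. The equations say that $z^{s_j}$ commutes with $a_j$ and $b_j$. So does $z^{-s_j}$, because $\opl_j=a_jb_j$ and $\opr_{j-1}=b_ja_j$. In particular $x_i$ commutes with $\opl_i$. Hence $z^\pm$ are endomorphisms of the representation.

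Suppose that $V$ is stable. Then $z^\pm$ are scalars, and so are all $x_i$, $\opl_i$ and $\opr_i$. Let $c$ and $e$ be the first and last vertices in the support of $V$. For $0\ne v\in V_c$, the vectors $v,\ a_{c+1}v,\ a_{c+2}a_{c+1}v,\dots$ span a subrepresentation $V'$ of dimension $\alpha_c+\dots+\alpha_{e'}$, with $e'\le e$. Dually, a nonzero covector on $V_e$ gives a quotient $V''$ of dimension $\alpha_{c'}+\dots+\alpha_e$, with $c'\ge c$. Since the $\vartheta_i$ decrease,
$$\sigma(V')\ge\sigma(\alpha_c+\dots+\alpha_e)\ge\sigma(V'')\ge\sigma(V).$$
Stability forces $V'=V$. So the dimension of $V$ is a root, and the $a_j$ in its support are invertible.

A semistable critical point is an extension of stable critical points of the same slope, and the slope determines the root. This proves the first claim. For the second, the dimension vector of a subrepresentation of a point of $X^\circ$ is a sum of roots $\epsilon_{c'}-\epsilon_d$ with $c'\ge c$. \qed

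\begin{lemma}\label{restrict}
The category $\cS(\unu)$ vanishes unless every member of $\unu$ is a multiple of a root. In that case, restriction to the product of the sets $X^\circ$ is fully faithful on $\cS(\unu)$.
\end{lemma}
\pf First consider a single dimension vector $\nu$. The complement of the semistable locus $X^{ss}$ is stratified by the HN lists $\umu\ne(\nu)$. Each stratum is open in the corresponding $G\times_PY$, and the determinant of its conormal bundle has weight $2\tau$. We use the quantization theorem \cite{Tel,HL}, which applies to this stratification by \cite{Hos}. It says that if, for every stratum, all weights $\xi$ of a $G$-module $U$ satisfy $\langle\lambda,\xi\rangle<2\langle\lambda,\tau\rangle$, then
$$(\C[X]\otimes U)^G\longrightarrow R\Gamma(X^{ss},\mathcal O\otimes U)^G$$
is a quasi-isomorphism.

Let $M,M'\in\cS(\nu)$ be minimal, and take $U=\Hom(\overline M,\overline{M'})$. Inequality (\ref{top}) holds for the weights of $\overline M^*$. It is strict for those of $\overline{M'}$, since $\sigma(\mu^1)>\sigma(\nu)$. So the theorem applies, and $\HOM(M,M')$ can be computed by a finite \v Cech complex for a cover of $X^{ss}$ by invariant homogeneous affine opens. The K\"unneth formula extends this to lists.

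Differentiating $d^2=W$ shows that every partial derivative of $W$ acts on the sheaf $\mathcal Hom(M,M')$ by a null-homotopic map. So its cohomology is supported on the critical locus. Now apply Lemma~\ref{critical} on each open set of the cover. \qed

Fix $\beta=\epsilon_c-\epsilon_d$ and $r\ge1$. Setting $a_{c+1}=\dots=a_{d-1}=1$ gives
$$[X^\circ/G]=[\gl_r^{\,h}/GL_r],\qquad h=2(d-c)-1-o(\beta).$$
This slice respects the bigrading, because $\deg a_j=0$. Its matrix coordinates $y_1,\dots,y_h$ are $x_c,b_{c+1},x_{c+1},\dots,b_{d-1},x_{d-1}$, with the loops at odd vertices left out. Their bidegrees alternate between $\omega_+$ and $\omega_-$. With $g=\lfloor h/2\rfloor$ and $y_{h+1}=0$, the potential becomes
\begin{equation}\label{quadratic}
W=\sum_{k=1}^{h-1}\pm\tr(y_ky_{k+1})=\sum_{k=1}^g\tr(y_{2k}y'_k),\qquad y_k'=\pm y_{2k-1}\pm y_{2k+1}.
\end{equation}
If $\beta$ is odd, then $h=2g$, and the $y_{2k}$ and $y'_k$ are coordinates. Put $Z=0$ in this case. If $\beta$ is even, then $h=2g+1$, and there is one more coordinate $y=y_h$, which ranges over $Z=\gl_r$. Let $A=\C[Z]^{GL_r}$. It is either $\C$ or the ring $\Sym_r$ of symmetric polynomials in the eigenvalues of $y$. For a list of multiples of roots, let $A$ be the tensor product of these rings. Write $\mathcal F(A)$ for the homotopy category of bigraded dg $A$-modules that are free of finite rank.

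\begin{lemma}\label{Phi}
Let $\unu=(r_1\beta_1,r_2\beta_2,\dots)$. If $r_u\ge2$ for some odd $\beta_u$, then $\cS(\unu)=0$. Otherwise there is a fully faithful exact functor $\Phi\colon\cS(\unu)\to\mathcal F(A)$.
\end{lemma}
\pf We write the proof for one member $r\beta$. For a list, take the product of the slices and apply the weight estimate to each factor.

Let $K$ be the Koszul factorization of (\ref{quadratic}) that resolves the structure sheaf of $\{y_2=y_4=\dots=0\}$. Its fibre is $\Lambda(\gl_r^{\,g})$. Kn\"orrer periodicity \cite{Kn} says that $M_0\mapsto K\otimes M_0$ is an equivalence from finite free equivariant dg modules over $\C[Z]$ to factorizations on the slice.

We recall the argument in our grading, writing $\Hom$ for maps linear over the entries of the $y_{2k}$ and $y'_k$. The complex $\Hom(K,K)$ has cohomology $\C$, which gives full faithfulness. For any $M$, the dg $\C[Z]$-module $M_0=\Hom(K,M)$ has finite-dimensional fibre, because (\ref{quadratic}) is nondegenerate transversally to $Z$. So it has a finite minimal model, as in Lemma~\ref{minimal}. The cone of $K\otimes M_0\to M$ is killed by $\Hom(K,-)$. It is thus acyclic on $\{y_2=y_4=\dots=0\}$ and has zero fibre.

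Now let $M\in\cS(r\beta)$ be minimal, and write its restriction to the slice as $K\otimes M_0$, with $M_0$ minimal. Then $\Lambda(\gl_r^{\,g})\otimes\overline{M_0}$ is a subquotient of $\overline M$ as a representation of the diagonal $GL_r$. Let $J$ consist of the first slot of each colour in $\beta$. The support of $\beta$ has $h-1$ more arrows than vertices, so $\sn(J)=(h-1)(r-1)$. The first coordinate of the weights of $\Lambda(\gl_r^{\,g})$ takes both values $\pm g(r-1)$. By (\ref{window}), every weight $\xi$ of $\overline{M_0}$ satisfies
$$|\xi_1|+g(r-1)\le\tfrac12(h-1)(r-1).$$
If $h=2g$ and $r\ge2$, this forces $M_0=0$. In the other cases it forces $\xi_1=0$, so $GL_r$ acts trivially on $\overline{M_0}$. Then $M_0=\C[Z]\otimes_A\Phi(M)$, where $\Phi(M)=M_0^{GL_r}$. Lemma~\ref{restrict} completes the proof. \qed

\begin{lemma}\label{polynomial}
The category $\mathcal F(A)$ is generated by $A$ under shifts and cones, and $K_0(\mathcal F(A))$ is free of rank one over $\Z[q,q^{-1}]$.
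\end{lemma}
\pf Let $A\otimes U\ne0$ be minimal. The generators of $A$ have $\ell\ge2$, and $d$ has $\ell=2$. On the part of $U$ of lowest $\ell$-degree we therefore have $d=\sum_kp_kD_k$, where the $p_k$ are the generators of $A$ with $\ell=2$ and the $D_k$ are operators on that part. Since $d^2=0$, the $D_k$ anticommute and square to zero, so they kill a common homogeneous vector. This vector generates a dg submodule isomorphic to a shift of $A$, with free quotient. Induction on the rank gives the first claim. The Euler characteristic of the fibre shows that $[A]$ is not torsion. \qed

We next construct objects for the roots. On $X_\beta$, formula (\ref{quadratic}) holds globally if each $b_j$ is replaced by the invariant function $a_jb_j$. Let $\cE_\beta$ be the resulting Koszul factorization, with all its generators given the weight
$$\tfrac12(e_{d-1}-e_c)=\tfrac12\sum_{c<j<d}(e_j-e_{j-1}).$$
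This weight satisfies (\ref{zonotope}), and its tight sets are the final segments of $\{c,\dots,d-1\}$. So $\cE_\beta\in\cS(\beta)$, and $\Phi(\cE_\beta)=A$. Moreover, $\ch\cE_\beta$ is a unit times $(q-q^{-1})^gw_\beta$. Since $g=d-c-1-\lfloor o(\beta)/2\rfloor$, formula (\ref{rootword}) allows us to shift $\cE_\beta$ so that
$$\ch\cE_\beta=E_\beta.$$

\begin{lemma}\label{divided}
For even $\beta$, the object $\cE_\beta^{*r}$ lies in $\cS(r\beta)$. Up to shift, $\Phi(\cE_\beta^{*r})$ is the ring of all polynomials in the $r$ eigenvalues of $y$, as a module over $A=\Sym_r$.
\end{lemma}
\pf The first claim follows from Lemma~\ref{tight}. For the second we ignore shifts. Let $B\subset GL_r$ be the upper triangular subgroup, with Lie algebra $\mathfrak b$ and nilradical $\mathfrak n$. Over $X^\circ$, the map $\pi$ is $[\mathfrak b^h/B]\to[\gl_r^{\,h}/GL_r]$. The line $\cL$ has weight $(h-1)\rho=2g\rho$, and $\omega_\pi=\cL^{-2}$. So on the slice, $\cE_\beta^{*r}$ is the pushforward of $\cL^{-1}$ from the locus
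$$y_{2k}\in\mathfrak n,\qquad y'_k\in\mathfrak b,\qquad y\in\mathfrak b.$$
Apply $\Hom(K,-)$ and use the projection formula. For each $k$ we obtain the complex $\C[\mathfrak n\times\mathfrak b]\otimes\Lambda(\gl_r)$, whose differential wedges with the point of $\mathfrak n$ and contracts with the point of $\mathfrak b=\mathfrak n^\perp$. This is a Koszul complex with cohomology $\det\mathfrak n$, of weight $2\rho$. These $g$ lines cancel $\cL^{-1}$.

What remains is the pushforward of $\mathcal O$ along the Grothendieck--Springer map $[\mathfrak b/B]\to[\gl_r/GL_r]$. It is well known that this has no higher cohomology and equals $\C[\gl_r]\otimes_A\C[\mathfrak b/\mathfrak n]$. \qed

The polynomial ring is free over $\Sym_r$, and its graded rank is $[r]!$ up to a unit. As $\Phi$ is fully faithful and idempotents split in $\cS(r\beta)$, a shifted summand $\cE_\beta^{(r)}$ of $\cE_\beta^{*r}$ satisfies
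$$\Phi(\cE_\beta^{(r)})\cong A\ \text{ up to shift},\qquad[\cE_\beta^{*r}]=[r]!\,[\cE_\beta^{(r)}].$$
In particular $\ch\cE_\beta^{(r)}=E_\beta^{(r)}$. For odd $\beta$ put $\cE_\beta^{(1)}=\cE_\beta$. The functor $\Phi$ of Lemma~\ref{Phi} takes the external product of the $\cE_{\beta_u}^{(r_u)}$ to a shift of $A$. By Lemma~\ref{polynomial}, $\Phi$ is an equivalence.

\sect{$K_0$ of the window categories}
We can now prove Theorem~\ref{main}.

\medskip
\emph{Part (b).} The HN lists with $\cS(\unu)\ne0$ are exactly the decompositions (\ref{kostant}), arranged by decreasing slope. By Lemma~\ref{HN} and the previous section, the corresponding piece of $\cM(\nu)$ is equivalent to $\mathcal F(A)$. It is generated by
\begin{equation}\label{PBW}
\cE_{\beta_1}^{(r_1)}*\cE_{\beta_2}^{(r_2)}*\cdots,
\end{equation}
whose endomorphism ring is $A$ and whose character is $E_{\beta_1}^{(r_1)}E_{\beta_2}^{(r_2)}\cdots$.

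\medskip
\emph{Part (a).} By (b) and Lemma~\ref{polynomial}, the objects (\ref{PBW}) form a basis of $K_0(\cM(\nu))$ over $\Z[q,q^{-1}]$. So its rank is $\dim U_q^+(\nu)$. The algebra homomorphism $\ch$ takes this basis into $U^+_\Z$, and its image contains the generators of $U^+_\Z$. It is therefore onto $U^+_\Z$, and comparing ranks shows that it is injective.

To define the comultiplication, we need the external product
$$K_0(\cM(\mu))\otimes_{\Z[q,q^{-1}]}K_0(\cM(\mu'))\longrightarrow K_0(\cM(\mu,\mu'))$$
to be bijective. The category $\cM(\mu,\mu')$ is the window for the doubled sequence $(s,s)$ and the dimension vector $(\mu,0,\mu')$. Its basis objects (\ref{PBW}) are, up to shift, the external products of basis objects for $\mu$ and for $\mu'$. This gives the bijection. By Lemma~\ref{character}, $\ch$ identifies restriction with the comultiplication of $U_q^+$. Hence $K_0(\cM)$ is a twisted bialgebra, and $\ch$ is an isomorphism of twisted bialgebras onto $U^+_\Z$.

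\medskip
\emph{Part (c).} We show by induction on $|\nu|$ that the $\cE_\ii$ generate $\cM(\nu)$ under shifts, cones and summands. The induction hypothesis handles every object (\ref{PBW}) except $\cE_\beta$, when $\nu=\beta$ is a nonsimple root.

The object $\cE_{w_\beta}$ is a twist of the structure sheaf of $\{b_{c+1}=\dots=b_{d-1}=0\}$. It is a Koszul factorization of rank $2^{d-c-1}$, whose restriction to the slice is minimal. As $s$ is standard, $o(\beta)\le1$, and this rank is $2^g$, the rank of $K$. So the corresponding module $M_0$ has rank one. Lemma~\ref{HN} gives a triangle
\begin{equation}\label{triangle}
F'\to\cE_{w_\beta}\to F''
\end{equation}
with $F''\in\cS(\beta)$ and $F'$ built from the other pieces. Those pieces are supported on the unstable locus, so $F'$ vanishes on $X^\circ$. Thus $\Phi(F'')$ has rank one, and $F''$ is a shift of $\cE_\beta$. This completes the induction.

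Since $\cM(\nu)$ is idempotent complete, the functor $\HOM(\bigoplus\cE_\ii,-)$ identifies it with the compact derived category of right dg modules over $R(\nu)$ \cite{Kel}. \qed

\sect{Comparison with KLR algebras and Khovanov's rings}
Take $s=(-,+,\dots,+)$, so that $1$ is the only odd vertex. For $N=3$ this is the labelling used in \cite{Kh}.

\begin{prop}
If $\nu_1\le1$, then $R(\nu)$ is quasi-isomorphic to the KLR algebra of type $A_{N-1}$ modulo dots on the strand labelled $1$. If $N=3$, then $R(\nu)$ is quasi-isomorphic to Khovanov's dg ring $R(\nu_1,\nu_2)$ for every $\nu$. On cohomology, horizontal concatenation of diagrams corresponds to $*$.
\end{prop}
\pf A dg ring with cohomology only in degree $0$ is quasi-isomorphic to that cohomology. So it suffices to compare cohomology rings and to check that they lie in degree $0$. The dot on $\cE_i$ is multiplication by $x_i$, where we put $x_1=0$. Symmetric polynomials in dots act through invariant functions on $X_\nu$, so they are central.

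\medskip
\emph{Size, for $\nu_1\le1$.} We compute $\HOM(\cE_\jj,\cE_\ii)=\Res_\jj\cE_\ii$ from (\ref{fibre}). A maximal chain of tight sets is a reordering of the slots, and by Lemma~\ref{tight} it determines the signs $\varepsilon_{kl}$. The resulting $\zeta$ is regular, because the odd colour is not repeated. So there is one term for each permutation of slots that turns $\ii$ into $\jj$. An inverted pair of colours $i,j$ contributes the bidegree
$$\kappa_{ij}-\kappa_{ji}+(\sn_{ij},0)-\sum_{h\colon i\to j}\deg h=(0,-\alpha_i\cdot\alpha_j).$$
All terms, and all dots, have cohomological degree $0$, so there are no differentials. The cohomology is thus free over the polynomials in dots, with the graded rank given by the KLR basis theorem \cite{KL}.

\medskip
\emph{Crossings.} For even $i$, Lemma~\ref{divided} identifies the endomorphisms of $\cE_i^{*r}$ with the nilHecke algebra, compatibly with dots. For $r=2$, let the crossing $\partial$ be the divided difference operator. Its images for larger $r$ are again divided differences, since their degree and their commutation with dots determine them.

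For distant $i,j$, the objects $\cE_{ij}$ and $\cE_{ji}$ coincide, and the crossing is the identity. For adjacent vertices $j-1,j$, put $Q=x_j-x_{j-1}$. The two objects are then shifts of the factorizations $(b_j,a_jQ)$ and $(b_jQ,a_j)$. The crossings are the maps with components $(1,Q)$ and $(Q,1)$. They have bidegree $(0,1)$ and commute with dots, and both composites equal $Q$. These are the KLR relations on two strands, up to the usual changes of sign.

\medskip
\emph{Three strands.} For three distinct labels, $\cE_\ii$ is a tensor product over pairs of slots, and each crossing acts by an even map on its own factor. So the braid relation holds.

For labels $iij$, let $\Psi\colon\cE_{iij}\to\cE_{jii}$ be the composite of two crossings. It is nonzero because the morphism spaces are torsion-free. Both $\Psi\partial$ and $\partial\Psi$ lie in the lowest degree part of the morphism space, which is one-dimensional. Sliding a dot through either of them produces the same correction term $\Psi$. So they are equal. The labels $jii$ are treated in the same way.

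For labels $iji$, compose the required relation with a crossing of $i$ and $j$, which is not a zero divisor. The result follows from the relations already checked.

We obtain a homomorphism from the stated quotient of the KLR algebra to $H^0(R(\nu))$. Both rings are free over the symmetric polynomials. Over their fraction field the source is a matrix algebra, since crossings of distinct labels become invertible and nilHecke algebras are matrix algebras. So the homomorphism is injective, and it is surjective by the count of graded dimensions.

\medskip
\emph{The case $N=3$, $\nu_1\ge2$.} Write $r=\nu_2$. Khovanov \cite{Kh} shows that his ring is acyclic if $\nu_1\ge3$, or if $\nu_1=2$ and $r=0$. In these cases (\ref{kostant}) has no solutions, so $R(\nu)$ is acyclic too.

For $\nu_1=2$ and $r\ge1$, he shows that each projective $P_\ii$ is a sum of contractible modules and $q$-shifts of $P_{12^{(r)}1}$. The endomorphisms of the latter have cohomology $\Sym_r/(x_1\cdots x_r)$, where the $x_k$ now denote the $r$ dots. So the cohomology of his ring lies in degree $0$. It is presented by the generators and relations that involve no crossing of two odd strands, together with the vanishing of the idempotents with two adjacent odd strands. The relations checked above and $\cE_1*\cE_1=0$ give a homomorphism from it to the cohomology of $R(\nu)$. It remains to check that
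\begin{equation}\label{corner}
\Sym_r/(x_1\cdots x_r)\longrightarrow H^*\END(\cE_1*\cE_2^{(r)}*\cE_1)
\end{equation}
is bijective.

By the case $\nu_1=1$ and the decompositions in \cite{Kh}, the object $\cE_2*\cE_1*\cE_2^{(r-1)}$ is the sum of $\cE_2^{(r)}*\cE_1$ and shifts of $\cE_1*\cE_2^{(r)}$. For $\beta=\alpha_1+\alpha_2$, the object $F'$ in (\ref{triangle}) is built from $\cE_1*\cE_2$. Multiplying on the left by $\cE_1$, we get, up to shifts,
$$\cE_1*\cE_2^{(r)}*\cE_1\cong\cE_1*\cE_2*\cE_1*\cE_2^{(r-1)}\cong\cE_1*\cE_\beta*\cE_2^{(r-1)}.$$
The last object has the form (\ref{PBW}), with endomorphism ring $\Sym_{r-1}$. The dot acts by zero on $\cE_\beta$, whose endomorphism ring is $\C$. So (\ref{corner}) is the map that sets one variable to zero, and this map is bijective. \qed

In particular, over $\C$, Khovanov's rings are equivariant Ext algebras of matrix factorizations on quiver spaces. This gives a geometric interpretation of the kind asked for in \cite{Kh}, with coherent objects in place of constructible ones.

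\sect{Perspectives}
We used characteristic zero for complete reducibility and for Bott's theorem, whereas the result of \cite{Kh} for $\gl(1|2)$ holds over any field. We have not given generators and relations for $R(\nu)$ when $m,n\ge2$. For $\gl(m|1)$ with $m\ge3$, our comparison with diagrammatic rings covers only weights with at most one odd strand.

The window formalism and the decomposition by slopes make little use of type $A$. Type $A$ enters through Lemma~\ref{critical} and the quadratic form (\ref{quadratic}). Negu\c t \cite{Neg} gives quivers with potential for the orthosymplectic superalgebras. An analogue of Theorem~\ref{main} for them would require their stable critical points, as well as a different local model at the odd non-isotropic roots. We have not proved such an analogue.

\sect{References}
\vspace{-0.5in}
\def\refname{}
\end{document}
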